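\documentclass[10pt,a4paper]{amsart}
\usepackage{amssymb,latexsym}

\newcommand{\C}{\mathbf C}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\PP}{\mathbf P}
\newcommand{\Aff}{\mathbf A}
\newcommand{\Cr}{\mathrm{Cr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dv}{\operatorname{div}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}

\title{Plane Cremona involutions up to stable conjugacy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:introduction}

Let $P(x)$ be a complex polynomial without multiple roots. The birational
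transformation
\begin{equation}
\label{eq:jonquieres}
\sigma_P:(x,u)\mapsto \Bigl(x,\frac{P(x)}{u}\Bigr)
\end{equation}
of the plane has order two, and it fixes the curve $u^2=P(x)$ pointwise.
Bertini (\cite{Be}) found that the Cremona group $\Cr_2$ contains only two
further types of involutions besides these de Jonqui\`eres involutions.
The modern form of his classification is due to Bayle and Beauville
(\cite{BB}). An involution $\sigma$ fixes at most one irrational curve,
and the normalization $C(\sigma)$ of this curve determines the conjugacy
class of $\sigma$. The curves which occur are the elliptic and
hyperelliptic curves, the smooth plane quartics, and the canonical curves
of genus $4$ on a quadric cone.

The group $\Cr_2$ is embedded in $\Cr_{2+n}$ by letting it act trivially on
$n$ new variables. Two elements or subgroups are called stably conjugate
if they become conjugate for some $n$. The comparison of conjugacy with
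stable conjugacy is the equivariant form of Zariski's cancellation problem.
Beauville, Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer (\cite{BCSS})
answered Zariski's problem by means of certain Ch\^atelet surfaces
$y^2-az^2=P(x)$, which are stably rational and not rational; the number of
auxiliary variables was lowered by Shepherd-Barron (\cite{SB}).
Non-cyclic subgroups of $\Cr_2$ which are stably linearizable and not
linearizable were studied by Lemire, Popov and Reichstein (\cite{LPR}) and
by Hassett and Tschinkel (\cite{HT}). Very recently, Tschinkel and Zhang
(\cite{TZ}) completed the determination of the stably rational quartic del
Pezzo surfaces and of the stably linearizable actions on quartic del Pezzo
surfaces. All these results concern the trivial stable class.

The problem of classifying finite subgroups of $\Cr_2$ up to stable
conjugacy was taken up by Bogomolov and Prokhorov (\cite{BP}, \cite{P}).
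For a group $G$ of prime order $p$ acting on a rational surface $X$ and
fixing a curve of genus $g>0$, they proved that the stable invariant
$H^1(G,\Pic X)$ is $(\Z/p\Z)^{2g}$. Other approaches to this group were
given by Shinder (\cite{Sh}) and by Kresch and Tschinkel (\cite{KT}).
Thus the genus of $C(\sigma)$ depends only on the stable class of $\sigma$.
This invariant is constant in families, and it does not tell how much of
the moduli of $C(\sigma)$ survives the stabilization.

In this paper, we solve the classification problem for order two.
The main theorem (Theorem \ref{main theorem}) says that
\emph{two involutions in $\Cr_2$ are stably conjugate if and only if either
they are conjugate, or their fixed curves are elliptic curves related by an
isogeny of odd degree.} In both cases they are already conjugate in
$\Cr_6$. So nothing is lost in genus at least two, while each stable class
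in genus one consists of a countable dense set of conjugacy classes. The
construction behind the theorem works over any field $k$ of characteristic
zero: an odd isogeny between the elliptic curves $y^2=P_1(x)$ and
$y^2=P_2(x)$ makes the Ch\^atelet surfaces $y^2-az^2=P_1(x)$ and
$y^2-az^2=P_2(x)$ stably birational, for every $a\in k^\times$
(Theorem \ref{thm:chatelet}).

Both halves of the proof rest on the $2$-torsion subgroup of the Jacobian
of the fixed curve. Each $2$-torsion point is the restriction of an
invariant function which is locally a norm. Following these functions
through a stable conjugacy, we obtain a morphism between the two fixed
curves which is bijective on the $2$-torsion points of the Jacobians. In
the other direction, an odd isogeny identifies the $2$-torsion points of
two elliptic curves. This identification allows us to write down a sixfold
$W$ with a projection to each of the two surfaces. The generic fiber of
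either projection is an intersection of two quadrics, of the kind
introduced by Colliot-Th\'el\`ene, Sansuc and Swinnerton-Dyer in their
descent on Ch\^atelet surfaces (\cite{CSS}). The isogeny gives a rational
point on one generic fiber, the dual isogeny gives one on the other, and
these points make both fibers rational.

The paper is divided as follows. In Section 2, we construct the morphism
between fixed curves. The argument applies to any prime order, and its
conclusion is Corollary \ref{cor:necessary}. In Section 3, we parametrize
the intersection of two quadrics, define $W$, and treat Ch\^atelet
surfaces. In Section 4, we state and prove the main theorem, and we give
applications to surfaces over $\C(t)$ and over $\Q$.

We end the introduction with two questions which we do not answer.
There are elements of order $p=3$ and $p=5$ in $\Cr_2$ fixing an elliptic
curve. Corollary \ref{cor:necessary} shows that an isogeny of degree prime
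to $p$ is necessary for their stable conjugacy, but we do not know whether
it is sufficient. We also do not know whether $\Cr_6$ can be replaced by a
smaller Cremona group in the main theorem.

\medskip
{\bf Notations.}
\begin{itemize}
\item[$\Cr_n$] : The group of birational transformations of $\PP^n$ over $\C$.
\item[$Y^\sigma$] : The fixed locus of an automorphism $\sigma$ of a variety $Y$.
\item[$K^\sigma$] : The fixed field of an automorphism $\sigma$ of a field $K$.
\item[$\ord_\Gamma$] : The order of vanishing along a prime divisor $\Gamma$.
\end{itemize}

\section{Fixed curves of stably conjugate automorphisms}
\label{sec:fixed curves}

\subsection{Models and fixed curves}
\label{subsec:models}
In this section the ground field is $\C$ and $p$ is a prime. We consider
pairs $(K,\sigma)$ of a finitely generated field $K$ over $\C$ and a
$\C$-automorphism $\sigma$ of order $p$. We extend $\sigma$ to the rational
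function field $K(w_1,\dots,w_n)$ by $\sigma(w_i)=w_i$.

\begin{definition}
\label{def:stable}
Two pairs $(K,\sigma)$ and $(K',\sigma')$ of the same transcendence degree
are stably conjugate if, for some $n$, there is a $\C$-isomorphism
$K(w_1,\dots,w_n)\simeq K'(w_1,\dots,w_n)$ which carries $\sigma$ to
$\sigma'$.
\end{definition}

For $K=K'=\C(x,u)$, this is conjugacy in $\Cr_{2+n}$. A model of
$(K,\sigma)$ is a smooth projective variety $Y$ with function field $K$ on
which $\sigma$ acts biregularly. Models exist by equivariant resolution of
singularities, and $Y^\sigma$ is smooth. If $X$ is a model of
$\sigma\in\Cr_2$, then $X^\sigma$ has at most one component which is a curve
of positive genus, and this curve does not depend on $X$ (\cite{BB},
\cite{dF}). We denote it by $C(\sigma)$, and we put $C(\sigma)=\emptyset$
if there is no such component.

\begin{theorem}[Bayle--Beauville \cite{BB}]
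\label{thm:BB}
Two involutions $\sigma,\sigma'\in\Cr_2$ are conjugate if and only if
$C(\sigma)\simeq C(\sigma')$. This includes the case where both are empty.
\end{theorem}

For a smooth connected projective variety $B$, we put
$$
H(B)=\{f\in\C(B)^\times \mid \dv f \text{ is divisible by } p\}/\C(B)^{\times p}.
$$
The map $f\mapsto \frac1p\dv f$ identifies $H(B)$ with the $p$-torsion
subgroup of $\Pic B$. Hence $H(B\times\PP^n)=H(B)$, and $H(B)$ has order
$p^{2g}$ if $B$ is a curve of genus $g$. A class in
$\C(B)^\times/\C(B)^{\times p}$ belongs to $H(B)$ if and only if at every
point of $B$ it has a representative which is a unit.

Let $h:Z\dashrightarrow B$ be a rational map, not necessarily dominant.
Given a class in $H(B)$, choose a representative which is a unit at the
image of the generic point of $Z$, and pull it back. Two such
representatives differ by the $p$-th power of a unit, so we obtain a
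homomorphism
$$
h^*:H(B)\to \C(Z)^\times/\C(Z)^{\times p}.
$$

\subsection{Local norms}
\label{subsec:local norms}
Let $Y$ be a model of $(K,\sigma)$. We put $F=K^\sigma$ and write
$N:K^\times\to F^\times$ for the norm.

\begin{definition}
\label{def:local norm}
An element $f\in F^\times$ is a local norm on $Y$ if
\begin{equation}
\label{eq:norm divisor}
\dv f=D+\sigma D+\cdots+\sigma^{p-1}D
\end{equation}
for some divisor $D$ on $Y$.
\end{definition}

Since $\dv f$ is invariant, this means that $p$ divides $\ord_\Gamma f$ for
every prime divisor $\Gamma$ of $Y$ with $\sigma\Gamma=\Gamma$.

\begin{lemma}
\label{lem:invariance}
A local norm on $Y$ is a local norm on every other model $Y'$ of
$(K,\sigma)$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a prime divisor of $Y'$ with $\sigma\Gamma=\Gamma$. The
birational map $Y'\dashrightarrow Y$ is defined at the generic point of
$\Gamma$ and sends it to a scheme point $y$ with $\sigma y=y$. Let $g$ be a
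local equation at $y$ of the divisor $D$ in (\ref{eq:norm divisor}). Then
$f/N(g)$ is a unit at $y$, hence a unit along $\Gamma$. Therefore
$\ord_\Gamma f=\ord_\Gamma N(g)=p\ord_\Gamma g$.
\end{proof}

From now on we speak of local norms without mentioning the model.

Let $Z$ be a prime divisor on a model which is fixed pointwise. The
ramification index of $K/F$ along $Z$ is $p$. Hence for any $f\in F^\times$
there is $g\in K^\times$ such that $f/N(g)$ is a unit along $Z$. Such a $g$
is unique up to a unit along $Z$, and the norm of a unit restricts to a
$p$-th power on $Z$. Thus we have a homomorphism
$$
r_Z:F^\times\to\C(Z)^\times/\C(Z)^{\times p},\qquad
r_Z(f)=\bigl(f/N(g)\bigr)\big|_Z .
$$

\begin{lemma}
\label{lem:pull back}
Let $Y$ and $Y'$ be models of $(K,\sigma)$, and let $Z\subset Y'$ be a prime
divisor fixed pointwise. The map $Y'\dashrightarrow Y$ induces a rational
map $h:Z\dashrightarrow B$ to a component $B$ of $Y^\sigma$, and
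$r_Z(f)\in h^*H(B)$ for every local norm $f$.
\end{lemma}
\begin{proof}
The map $Y'\dashrightarrow Y$ is equivariant and is defined at the generic
point of $Z$, which gives $h$. Fix a divisor $D$ on $Y$ satisfying
(\ref{eq:norm divisor}). For a scheme point $y\in B$, let $g_y$ be a local
equation of $D$ at $y$. Then $f_y=f/N(g_y)$ is a unit at $y$. For
$y,y'\in B$, the quotient $g_{y'}/g_y$ is a unit at the generic point of
$B$. As $\sigma$ acts trivially on $B$, we have
$$
(f_y/f_{y'})|_B=N(g_{y'}/g_y)|_B=\bigl((g_{y'}/g_y)|_B\bigr)^p .
$$
So the functions $f_y|_B$ represent a single class $\varepsilon$, and
$\varepsilon\in H(B)$. If $y$ is the image of the generic point of $Z$,
then $f_y$ is a unit along $Z$, and $r_Z(f)=f_y|_Z=h^*\varepsilon$.
\end{proof}

The next proposition provides enough local norms on a rational surface.
It is a form of the computation of $H^1(G,\Pic X)$ in \cite{BP}; the use
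of residues of Brauer classes for this purpose appears in \cite{KT}. We
give a proof, since we need the map $r_C$ itself.

\begin{proposition}
\label{prop:surjective}
Let $X$ be a model of an element $\sigma\in\Cr_2$ of order $p$, and let $C$
be a one-dimensional component of $X^\sigma$. Every $\varepsilon\in H(C)$
is of the form $r_C(f)$ for a local norm $f$.
\end{proposition}
\begin{proof}
We fix a primitive $p$-th root of unity and regard $\varepsilon$ as an
unramified class in $H^1(\C(C),\Z/p\Z)$. The quotient
$X/\langle\sigma\rangle$ is smooth along the image of $C$, which we identify
with $C$. Let $T$ be its minimal resolution. This surface is unirational,
hence rational. By the exact sequence of Artin and Mumford
(\cite[\S3, Theorem 1]{AM}), an unramified class on a smooth curve in a
simply connected smooth projective surface is the only non-zero residue of
some Brauer class of the function field. Thus there is $\beta\in\Br(F)$
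with residue $\varepsilon$ along $C$ and residue $0$ along all other
curves of $T$.

Under the extension $K/F$, residues are multiplied by the ramification
indices. The index along $C$ is $p$, so $\beta_K$ is unramified on $X$.
Since $\Br(X)=0$, we get $\beta_K=0$. Writing $K=F(\sqrt[p]{a})$, we
conclude that $\beta$ is the class of a cyclic algebra $(a,f)$ with
$f\in F^\times$.

Let $\Gamma$ be a prime divisor of $X$ with $\sigma\Gamma=\Gamma$. If
$\Gamma$ is fixed pointwise, then $p$ divides $\ord_\Gamma f$. Otherwise
$K/F$ is unramified along $\Gamma$ and the residue field extension has
degree $p$. After multiplying $a$ by a $p$-th power, it is a unit along the
image of $\Gamma$ in $T$, and its restriction $\bar a$ to this image is not
a $p$-th power. The residue of $\beta$ there is $\bar a^{\pm\ord_\Gamma f}$,
and it is trivial. Hence $p$ divides $\ord_\Gamma f$ in this case too, and
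$f$ is a local norm.

Dividing $f$ by a norm does not change $\beta$, so we may assume that $f$
is a unit along $C$. The order $m$ of $a$ along $C\subset T$ is prime to
$p$, and the residue of $\beta$ along $C$ is $(f|_C)^{\pm m}$. Therefore
$\varepsilon=r_C(f^{\pm m})$.
\end{proof}

\subsection{A morphism between the fixed curves}
\label{subsec:morphism}

\begin{theorem}
\label{thm:morphism}
Let $\sigma,\sigma'\in\Cr_2$ be stably conjugate elements of order $p$, and
assume that $C'=C(\sigma')$ is not empty. Then $C=C(\sigma)$ is not empty,
and there is a non-constant morphism $h:C'\to C$ such that
$h^*H(C)=H(C')$.
\end{theorem}
\begin{proof}
Let $X$ and $X'$ be models of $\sigma$ and $\sigma'$. For some $n$, the
varieties $Y=X\times\PP^n$ and $Y'=X'\times\PP^n$ are models of the same
pair. We apply Lemma \ref{lem:pull back} to $Z=C'\times\PP^n$. The
component $B$ has the form $B_0\times\PP^n$, where $B_0$ is a component of
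$X^\sigma$. Let $h_0:C'\times\PP^n\dashrightarrow B_0$ be the induced map.

Let $\varepsilon\in H(C')$. By Proposition \ref{prop:surjective}, there is a
local norm $f$ on $X'$ with $r_{C'}(f)=\varepsilon$. It is a local norm on
$Y'$, hence on $Y$ by Lemma \ref{lem:invariance}, and $r_Z(f)=\varepsilon$
in $H(Z)=H(C')$. Since $H(B)=H(B_0)$, Lemma \ref{lem:pull back} gives
$$
H(C')\subset h_0^*H(B_0).
$$
The left hand side is not zero. Therefore $B_0$ is a curve of positive
genus, that is, $B_0=C$, and $h_0$ is not constant. Every rational map from
$\PP^n$ to $C$ is constant, so $h_0$ factors through a morphism
$h:C'\to C$. The inclusion $h^*H(C)\subset H(C')$ is clear.
\end{proof}

\begin{corollary}
\label{cor:necessary}
Let $\sigma,\sigma'\in\Cr_2$ be stably conjugate elements of prime order
$p$. Then either $C(\sigma)\simeq C(\sigma')$, or these are elliptic curves
related by an isogeny of degree prime to $p$.
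\end{corollary}
\begin{proof}
By Theorem \ref{thm:morphism}, either both curves are empty, or there are
non-constant morphisms between them in both directions. In the second case
they have the same genus $g$. If $g\geq2$, then $h$ is an isomorphism by
the Hurwitz formula. If $g=1$, we choose the origins so that $h$ is an
isogeny. The map $h^*:H(C)\to H(C')$ is the restriction of the dual isogeny
to the $p$-torsion points. It is a surjection between groups of order
$p^2$, so it is injective, and $p$ does not divide $\deg h$.
\end{proof}

\section{Odd isogenies and Ch\^atelet surfaces}
\label{sec:isogenies}

\subsection{An intersection of two quadrics}
\label{subsec:two quadrics}
Let $F$ be a field of characteristic zero, $A$ a quadratic \'etale
$F$-algebra, and $L$ a cubic \'etale $F$-algebra. We put $M=L\otimes_FA$.
The conjugation of $A$, and its $L$-linear extension to $M$, are denoted by
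a bar. We regard $A$ and $M$ as affine spaces over $F$ of dimension $2$ and
$6$, with open subsets $A^\times$ and $M^\times$.

\begin{definition}
\label{def:V}
For an element $\vartheta\in L$ with $L=F[\vartheta]$, we define
$$
V(\vartheta)=\{(t,\omega)\in\Aff^1\times M^\times\mid
\omega\bar\omega=1+t\vartheta\}.
$$
\end{definition}

Over an algebraic closure of $F$, the element $\vartheta$ has three
components $\vartheta_j$, and $V(\vartheta)$ is given by
\begin{equation}
\label{eq:split V}
\alpha_j\beta_j=1+t\vartheta_j\neq0\qquad(j=1,2,3).
\end{equation}
Thus it is geometrically integral of dimension $4$. The following
proposition is a Hermitian variant of the projection from a line, which is
used in \cite{CSS} to parametrize intersections of two quadrics; compare
also \cite{BCSS} and \cite{SB}.

\begin{proposition}
\label{prop:rational}
The variety $V(\vartheta)$ is rational over $F$.
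\end{proposition}
\begin{proof}
We write an element of $M$ as $m=[m]_0+[m]_1\vartheta+[m]_2\vartheta^2$
with $[m]_i\in A$. Since $t=[\omega\bar\omega]_1$, we may identify
$V(\vartheta)$ with the intersection of $M^\times$ and
$$
V^*=\{\omega\in M\mid [\omega\bar\omega]_0=1,\ [\omega\bar\omega]_2=0\}.
$$
By (\ref{eq:split V}), the complement of $V(\vartheta)$ in $V^*$ lies over
finitely many values of $t$, and it has dimension at most $3$.

For $(b_1,b_2)\in A\times A\simeq\Aff^4$, we put
$$
b=1+b_1\vartheta+b_2\vartheta^2,\qquad q_i=[b\bar b]_i,
$$
so that $\bar q_i=q_i$. We look for a point of $V^*$ of the form
$\omega=1+b/c$ with $c\in A^\times$. Since
$c\bar c\,\omega\bar\omega=c\bar c+\bar cb+c\bar b+b\bar b$, the two
equations of $V^*$ become
$$
\bar c+c+q_0=0,\qquad \bar c\,b_2+c\,\bar b_2+q_2=0 .
$$
They are satisfied by
\begin{equation}
\label{eq:c}
c=\frac{q_2-q_0b_2}{b_2-\bar b_2}.
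\end{equation}

We check that this $c$ is invertible for general $(b_1,b_2)$. Over an
algebraic closure, $b_1,b_2,\bar b_1,\bar b_2$ are four independent
coordinates. If we put $b_1=b_2=0$, the polynomial $q_2-q_0b_2$ becomes
$\bar b_2$. Hence it is not zero, and by symmetry $q_2-q_0\bar b_2$ is not
zero either. Thus $c\bar c$ is a non-zero rational function.

We have obtained a rational map $\Aff^4\dashrightarrow V^*$ over $F$. It has
a rational left inverse, because $c=([\omega]_0-1)^{-1}$ and
$b=c(\omega-1)$. It is therefore birational onto an irreducible subvariety
of dimension $4$, which can only be the closure of $V(\vartheta)$.
\end{proof}

\subsection{The action of an odd isogeny on the $x$-line}
\label{subsec:x line}
Let $k$ be a field of characteristic zero, and let $P_1,P_2\in k[x]$ be
monic cubic polynomials without multiple roots. We consider the elliptic
curves $E_i:y^2=P_i(x)$, and we assume that there is an isogeny
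$$
\varphi_1:E_1\to E_2
$$
of odd degree $d$ defined over $k$. Let $\varphi_2:E_2\to E_1$ be the dual
isogeny. Since $\varphi_i$ commutes with $-1$, it acts on the
$x$-coordinates by a rational function $R_i\in k(x)$. We put
$L=k[x]/(P_1)$, and we denote the class of $x$ by $\theta_1$.

\begin{lemma}
\label{lem:square}
\begin{enumerate}
\item
The element $\theta_2=R_1(\theta_1)\in L$ is well defined. Its
characteristic polynomial is $P_2$, and $R_2(\theta_2)=\theta_1$. In
particular $L=k[\theta_2]$.
\item
Each of the elements
$$
(x-\theta_1)(R_1(x)-\theta_2),\qquad (x-\theta_2)(R_2(x)-\theta_1)
$$
is the square of a unit of $L\otimes_kk(x)$.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The composite $\varphi_2\varphi_1$ is the multiplication by $d$, which
is the identity on the $2$-torsion points. Hence $R_1$ and $R_2$ induce
mutually inverse bijections between the roots of $P_1$ and those of $P_2$.

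2. By the first part the situation is symmetric, and we treat the first
element. The function $z=x/y$ is a local parameter at the origin of $E_i$,
and $x=z^{-2}+\cdots$ because $P_i$ is monic. We have
$\varphi_1^*z=\gamma z+\cdots$ with $\gamma\in k^\times$. So $R_1(x)/x$
takes the value $\gamma^{-2}$ at $x=\infty$.

Let $e$ be a root of $P_1$ and let $Q_e=(e,0)$. The function
$R_1(x)-R_1(e)$ on $E_1$ has double poles at the points of $\ker\varphi_1$,
double zeros at the points of $Q_e+\ker\varphi_1$, and no other zeros or
poles. As $d$ is odd, the first set consists of the origin and $(d-1)/2$
pairs of opposite points, and the second consists of $Q_e$ and $(d-1)/2$
such pairs. Let $J(x)$ and $G_e(x)$ be the monic polynomials whose roots
are the $x$-coordinates of the pairs in the first and in the second set.
They have coefficients in $k$ and in $k(e)$, respectively. A comparison of
divisors and leading terms gives
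\begin{equation}
\label{eq:lattes}
R_1(x)-R_1(e)=(x-e)\Bigl(\frac{G_e(x)}{\gamma J(x)}\Bigr)^2 .
\end{equation}
The algebra $L$ is a product of fields $k(e)$, and the assertion follows.
\end{proof}

\subsection{The sixfold $W$ and its two projections}
\label{subsec:W}
We keep the assumptions of \S\ref{subsec:x line}. Let $a\in k^\times$, and
put $A=k[s]/(s^2-a)$ and $M=L\otimes_kA$. The surface
$$
S_i=\{(x_i,\xi_i)\in\Aff^1\times A^\times\mid \xi_i\bar\xi_i=P_i(x_i)\}
$$
is an open subset of the Ch\^atelet surface $y^2-az^2=P_i(x)$.

\begin{definition}
\label{def:W}
We define $W\subset S_1\times S_2\times M^\times$ by the equations
\begin{equation}
\label{eq:W}
\zeta\bar\zeta=(x_1-\theta_1)(x_2-\theta_2),\qquad
N_{M/A}(\zeta)=\xi_1\xi_2,
\end{equation}
where $\zeta$ is the coordinate of $M^\times$. The projection $W\to S_i$ is
denoted by $\pi_i$.
\end{definition}

The norm from $L$ to $k$ of the first equation is
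$N_{M/A}(\zeta)\overline{N_{M/A}(\zeta)}=P_1(x_1)P_2(x_2)$. Hence, if
$(x_1,\xi_1)\in S_1$ and $(x_2,\zeta)$ satisfies the first equation, then
$\xi_2=N_{M/A}(\zeta)/\xi_1$ automatically satisfies the equation of $S_2$.
Eliminating $\xi_2$, we obtain
\begin{equation}
\label{eq:W over S1}
W\simeq\{(x_1,\xi_1;x_2;\zeta)\in S_1\times\Aff^1\times M^\times\mid
\zeta\bar\zeta=(x_1-\theta_1)(x_2-\theta_2)\}.
\end{equation}
Over an algebraic closure, this is the product of an open subset of the
$(x_1,x_2)$-plane and a torus of dimension $4$. So $W$ is geometrically
integral of dimension $6$.

\begin{proposition}
\label{prop:fiber}
The generic fiber of $\pi_1$ is isomorphic to the variety $V(\vartheta)$
over $k(S_1)$, where $\vartheta=(R_1(x_1)-\theta_2)^{-1}$. The same holds
for $\pi_2$ with the indices $1$ and $2$ exchanged.
\end{proposition}
\begin{proof}
Since $\theta_2$ generates $L$, the element $\vartheta$ generates
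$L\otimes k(x_1)$ over $k(x_1)$. By Lemma \ref{lem:square}, there is a unit
$g$ of $L\otimes k(x_1)$ with $g^2=(x_1-\theta_1)(R_1(x_1)-\theta_2)$. Note
that $\bar g=g$. In the coordinates
\begin{equation}
\label{eq:substitution}
\omega=\zeta/g,\qquad t=x_2-R_1(x_1),
\end{equation}
the equation in (\ref{eq:W over S1}) reads
$$
\omega\bar\omega=\frac{x_2-\theta_2}{R_1(x_1)-\theta_2}=1+t\vartheta .
$$
Both (\ref{eq:W}) and Lemma \ref{lem:square} are symmetric in the two
indices, which gives the statement for $\pi_2$.
\end{proof}

\begin{theorem}
\label{thm:chatelet}
Let $k$ be a field of characteristic zero, and let $P_1,P_2\in k[x]$ be
monic cubic polynomials without multiple roots. Assume that the curves
$y^2=P_1(x)$ and $y^2=P_2(x)$ are related by a $k$-isogeny of odd degree.
Then, for every $a\in k^\times$, the products of the surfaces
$$
y^2-az^2=P_1(x),\qquad y^2-az^2=P_2(x)
$$
with $\PP^4$ are birational to each other over $k$.
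\end{theorem}
\begin{proof}
By Propositions \ref{prop:rational} and \ref{prop:fiber}, both products are
birational to $W$.
\end{proof}

\section{Stable conjugacy classes of involutions}
\label{sec:main}

\subsection{Statement of the classification}
\label{subsec:statement}
We recall from \S\ref{subsec:models} that $C(\sigma)$ is the curve of
positive genus fixed by $\sigma$, possibly empty, and that $\Cr_2$ is
embedded in $\Cr_{2+n}$ by the trivial action on the new variables.

\begin{theorem}[Main Theorem]
\label{main theorem}
For two involutions $\sigma_1,\sigma_2\in\Cr_2$, the following conditions
are equivalent.
\begin{enumerate}
\item
They are stably conjugate.
\item
They are conjugate in $\Cr_6$.
\item
Either they are conjugate in $\Cr_2$, or $C(\sigma_1)$ and $C(\sigma_2)$
are elliptic curves related by an isogeny of odd degree.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem \ref{main theorem}}
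\label{subsec:proof}
We first show that the construction of \S\ref{subsec:W} is compatible with
the involutions (\ref{eq:jonquieres}).

\begin{proposition}
\label{prop:equivariant}
Let $P_1,P_2\in\C[x]$ be monic cubic polynomials without multiple roots,
such that the curves $y^2=P_i(x)$ are related by an isogeny of odd degree.
Then $\sigma_{P_1}$ and $\sigma_{P_2}$ are conjugate in $\Cr_6$.
\end{proposition}
\begin{proof}
We take $k=\C$ and $a=1$ in \S\ref{subsec:W}. Then $L=\C^3$ and
$A=\C\times\C$, and the bar exchanges the two factors of $A$. Writing
$\xi_i=(u_i,v_i)$, we see that $S_i$ is the surface $u_iv_i=P_i(x_i)\neq0$.
Its function field is $K_i=\C(x_i,u_i)$, and $\xi_i\mapsto\bar\xi_i$ is the
involution $\sigma_{P_i}$. The map
$$
\sigma:(x_1,\xi_1;x_2,\xi_2;\zeta)\mapsto
(x_1,\bar\xi_1;x_2,\bar\xi_2;\bar\zeta)
$$
preserves (\ref{eq:W}). It is an involution of $W$, and it induces
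$\sigma_{P_i}$ on the subfield $K_i$ of $\C(W)$. It is enough to prove, for
$i=1,2$, that
\begin{equation}
\label{eq:invariant basis}
\C(W)=K_i(w_1,\dots,w_4)\quad\text{for some $\sigma$-invariant
$w_1,\dots,w_4$}.
\end{equation}
Indeed, the $w_j$ are then algebraically independent over $K_i$ because
$\dim W=6$, so the extensions of $\sigma_{P_1}$ and $\sigma_{P_2}$ to six
variables are both isomorphic to the pair $(\C(W),\sigma)$.

By symmetry we may take $i=1$. We use the coordinates
(\ref{eq:substitution}), and we write $\omega=(\alpha_j,\beta_j)_{j=1,2,3}$.
By Proposition \ref{prop:fiber}, $\C(W)$ is the function field over $K_1$
of the variety (\ref{eq:split V}). The components of $g$ and $\vartheta$
lie in $\C(x_1)$. Hence $\sigma$ fixes $t$ and $\vartheta_j$, and it
exchanges $\alpha_j$ and $\beta_j$. Put $F=K_1^\sigma$ and $s=u_1-v_1$.
Then $\sigma s=-s$ and $K_1=F(s)$. The functions
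$$
y_j=\frac{\alpha_j+\beta_j}{2},\qquad z_j=\frac{\alpha_j-\beta_j}{2s}
$$
are $\sigma$-invariant, and they transform (\ref{eq:split V}) into
$$
y_j^2-s^2z_j^2=1+t\vartheta_j\neq0\qquad(j=1,2,3).
$$
These are the equations of the variety $V(\vartheta)$ over $F$ formed with
the quadratic algebra $K_1$ and the cubic algebra $F^3$. By Proposition
\ref{prop:rational}, its function field $F(t,y_j,z_j)$ is equal to
$F(w_1,\dots,w_4)$ for suitable $w_1,\dots,w_4$. This field consists of
$\sigma$-invariant elements, and together with $K_1$ it generates $\C(W)$.
This proves (\ref{eq:invariant basis}).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
It is clear that (2) implies (1). Assume (1). By Corollary
\ref{cor:necessary} with $p=2$, the curves $C(\sigma_1)$ and $C(\sigma_2)$
are either isomorphic, or elliptic and related by an odd isogeny. In the
first case $\sigma_1$ and $\sigma_2$ are conjugate by Theorem \ref{thm:BB}.
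Thus (3) holds.

Assume (3). We only have to treat the elliptic case. Choose equations
$y^2=P_i(x)$ for $C(\sigma_i)$, with $P_i$ monic of degree $3$. Since
$C(\sigma_{P_i})\simeq C(\sigma_i)$, Theorem \ref{thm:BB} shows that
$\sigma_i$ is conjugate to $\sigma_{P_i}$ in $\Cr_2$. Now Proposition
\ref{prop:equivariant} gives (2).
\end{proof}

\subsection{Consequences}
\label{subsec:consequences}
By Theorem \ref{thm:BB}, the conjugacy classes of involutions fixing an
elliptic curve are parametrized by the $j$-line.

\begin{corollary}
\label{cor:dense}
Each stable conjugacy class of involutions fixing an elliptic curve
corresponds to a countable subset of the $j$-line which is dense in the
classical topology.
\end{corollary}
\begin{proof}
An isogeny class is countable. The curve with period $\tau$ is related by
an odd isogeny to the curve with period $(l\tau+m)/n$, whenever $l,n$ are
odd positive integers and $m\in\Z$. These periods are dense in the upper
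half plane.
\end{proof}

The main theorem also shows that the hypothesis of Theorem
\ref{thm:chatelet} is necessary for a generic value of $a$.

\begin{corollary}
\label{cor:function field}
Let $P_1,P_2\in\C[x]$ be monic cubic polynomials without multiple roots.
The surfaces $y^2-tz^2=P_i(x)$ $(i=1,2)$ are stably birational over $\C(t)$
if and only if the curves $y^2=P_i(x)$ are related by an isogeny of odd
degree.
\end{corollary}
\begin{proof}
The ``if'' part is a case of Theorem \ref{thm:chatelet}. For the converse,
we extend the scalars to $\C(s)$, where $s^2=t$, and put $u=y+sz$ and
$v=y-sz$. The function field of the $i$-th surface becomes $\C(x,u)(s)$.
The Galois automorphism acts by $\sigma_{P_i}$ on $\C(x,u)$ and by
$s\mapsto-s$. We can replace the variable $s$ by the invariant variable
$s(u-v)$. Hence a stable birational equivalence over $\C(t)$ gives a stable
conjugacy between $\sigma_{P_1}$ and $\sigma_{P_2}$, and Corollary
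\ref{cor:necessary} applies.
\end{proof}

Finally we give an example over $\Q$ in which cancellation fails outside
the stably rational class.

\begin{corollary}
\label{cor:example}
The surfaces
$$
y^2+z^2=x(x+5)(x+32),\qquad y^2+z^2=x(x+125)(x+128)
$$
become birational over $\Q$ after multiplication by $\PP^4$. They are not
birational over $\Q$, and they are not stably rational over $\Q$.
\end{corollary}
\begin{proof}
Let $P_1$ and $P_2$ be the two cubic polynomials. The function
$R(x)=x(x-40)^2/(x-4)^2$ satisfies
$$
R(x)+125=\frac{(x+5)(x+20)^2}{(x-4)^2},\qquad
R(x)+128=\frac{(x+32)(x+8)^2}{(x-4)^2}.
$$
Thus $P_2(R(x))/P_1(x)$ is a square in $\Q(x)$, and $R$ lifts to an isogeny
of degree $3$ over $\Q$. Theorem \ref{thm:chatelet} gives the first
assertion.

Each surface has a smooth projective model which is a conic bundle over the
$x$-line with four degenerate fibers, lying over $\infty$ and the roots of
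$P_i$. The two components of each of these fibers are conjugate over
$\Q(\sqrt{-1})$. So the model has Picard number $2$ over $\Q$, and its
canonical class has square $4$. Its real locus has two connected
components. The number of real components is a stable birational invariant
of smooth projective varieties, and hence the surface is not stably
rational.

By Iskovskikh's theorem (\cite[\S2]{I}), a birational map between such
models is a composite of elementary links, and a link starting from a conic
bundle with $K^2=4$ is of one of two kinds. The first is an elementary
transformation, which does not change the four points of the base under the
degenerate fibers. The second exchanges the two conic bundle structures of
a quartic del Pezzo surface. Geometrically, this surface is a double cover
of $\PP^1\times\PP^1$ branched along a smooth curve of bidegree $(2,2)$,
and for either projection the four points are the branch points of this
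curve. Therefore the $j$-invariant of the four points is a birational
invariant. The differences between the roots are $5,27,32$ for $P_1$ and
$3,125,128$ for $P_2$. These triples are not proportional, so the two
$j$-invariants are different.
\end{proof}

\end{document}
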